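# Almost every polynomial is hyperbolic or infinitely renormalizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$, Lebesgue almost every complex polynomial of degree $d$ is hyperbolic or infinitely renormalizable. This was known for polynomials with a single critical point. The proof rests on a transversality estimate that is uniform over parapuzzle pieces of any dimension and requires no expansion along critical orbits.

## 1. Introduction

Let $\mathcal P_d\cong\mathbb C^{d-1}$ be the space of monic centered polynomials of degree $d$. A polynomial is *hyperbolic* if every critical point tends to $\infty$ or to an attracting cycle. It is *finitely renormalizable* if the periods of its renormalizations (polynomial-like first returns around a critical point, with connected Julia set) are bounded, as in [KvS]. Otherwise it is *infinitely renormalizable*.

**Theorem A.** *For every $d\ge 2$, Lebesgue almost every $f\in\mathcal P_d$ is hyperbolic or infinitely renormalizable.*

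Collet–Eckmann polynomials and polynomials with Cantor Julia set are finitely renormalizable. So we obtain:

**Corollary B.** *The following subsets of $\mathcal P_d$ have measure zero:*

1. *the finitely renormalizable part of the bifurcation locus;*
2. *the non-hyperbolic Collet–Eckmann polynomials;*
3. *the polynomials with Cantor Julia set and a non-escaping critical point.*

**Previous results.** Theorem A is due to Shishikura [Sh] for $d=2$. Avila, Lyubich and Shen [ALS] proved it for the one-parameter families $z^d+c$. With several critical points, Kozlovski and van Strien [KvS] proved the topological counterpart: finitely renormalizable polynomials without neutral cycles are limits of hyperbolic ones.

The measure-theoretic results I know for several critical points assume restricted recurrence or expansion. Aspenberg [As] proved that semi-hyperbolic rational maps form a null set. Aspenberg, Bylund and Cui [ABC1] proved that slowly recurrent Collet–Eckmann rational maps with non-empty Fatou set are density points of hyperbolic maps. They removed slow recurrence for $z^d+c$ in [ABC2].

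Theorem A allows arbitrary recurrence and interaction of the critical points. Its analogue for all rational maps is false [Re]. We prove nothing about the measure of the infinitely renormalizable parameters.

**Method.** The proof in [ALS] compares a one-dimensional parapuzzle with the dynamical plane. In higher dimension there is no Koebe theorem, and holomorphic motions need not extend. We proceed in four steps.

1. We prove a priori bounds on entire parapuzzle pieces (§4).
2. We deduce uniform transversality (§5).
3. We deduce that these parapuzzle pieces have bounded geometry in their Kobayashi metric. Plurisubharmonicity of Jacobians then replaces distortion estimates (§6).
4. We show that few non-hyperbolic parameters have a very large modulus (§7), and that almost all of them have one (§8).

The passage from bounded to large moduli follows the strategy of [ALS]. Proposition 4.1 adapts arguments from [AKLS, KSS, KvS]. The operator $1-S_*$ comes from Thurston's and Epstein's approach to transversality [Ep]. The use of critical points to destroy line fields follows McMullen [McM].

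## 2. Tools

A *disc* is a Jordan domain, and $D(x,r)$ is a round disc. Let $Q(U)$ be the space of holomorphic quadratic differentials on a disc $U$ with $\|q\|=\int|q|<\infty$. In $Q(U,v)$ a simple pole at $v$ is allowed. The letter $C$ denotes constants that may change from line to line.

We use freely the Koebe theorem, the Hardy–Littlewood maximal inequality, the measurable Riemann mapping theorem, Hölder distortion of area by quasiconformal maps, and the $\lambda$-lemma with Słodkowski's extension theorem [Sl]. We also use the following results.

**(T1) Covering Lemma** [KL]. Let $g:(U,A',A)\to(V,B',B)$ be a branched covering between nested triples of discs, of degree at most $N$ on $U$ and at most $k$ on $A'$. Let $0<\eta\le1$. There is $\varepsilon(\eta,N)>0$ such that, if
$$0<\operatorname{mod}(U\setminus A)<\varepsilon\quad\text{and}\quad\operatorname{mod}(B'\setminus B)>\eta\operatorname{mod}(U\setminus A),$$
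then $\operatorname{mod}(V\setminus B)<2\eta^{-1}k^2\operatorname{mod}(U\setminus A)$.

**(T2) Holonomy** [DH, Ch. IV]. Let $h_t$ be a holomorphic motion of $\mathbb C$ over $\mathbb D$, and let $y$ be holomorphic. Then $t\mapsto h_t^{-1}(y(t))$ is constant or locally quasiregular, with dilatation bounded by that of $h_t$.

**(T3) Bers projection** [GL]. For a disc $U$ there is a bounded holomorphic map $\Phi$ from the unit ball of Beltrami differentials on $U$ to a Banach space. Its fibers are the Teichmüller classes relative to $\partial U$. Its derivative at $0$ induces an isomorphism of $Q(U)^*$ onto the target. All bounds are universal.

For measurable $A$, let $\underline\theta(A|U)$ and $\overline\theta(A|U)$ be the infimum and supremum of $\int_{A\cap U}|q|$ over $q\in Q(U)$ with $\|q\|=1$. Both are conformal invariants.

**(T4) Luecking's theorem** [Lu]. If $A$ has density at least $\eta$ in every hyperbolic ball of radius $R$ in $U$, then $\underline\theta(A|U)\ge c(\eta,R)>0$.

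**Lemma 2.1.**

(a) *If $\operatorname{mod}(U\setminus U')\ge M>0$, then $\overline\theta(U'|U)\le r(M)^2$, where $r(M)<1$ and $r(M)\le4e^{-2\pi M}$.*

(b) *If $g:U'\to U$ is proper of degree two, then $\underline\theta(g^{-1}A|U')\ge\frac14\underline\theta(A|U)$.*

(c) *For $q\in Q(U,v)$ we have $\int_{A\cap U}|q|\ge\frac12\underline\theta(A|U)\|q\|$.*

(d) *Let $x\in U$ and $\rho=\operatorname{dist}(x,\partial U)$. The density of $A$ in $D(x,\rho/2)$ is at most $C\,\overline\theta(A|U)$. If $\underline\theta(A|U)\ge\eta$, its density in $D(x,C\rho)$ is at least $1/C$, where $C=C(\eta)$.*

*Proof.* For $\phi$ holomorphic on $\mathbb D$, the circular means of $|\phi|$ increase. Hence
$$\int_{|z|<r}|\phi|\le r^2\int_{\mathbb D}|\phi|,\qquad \int_{\mathbb D}\frac{|\phi|}{|z|}\le2\int_{\mathbb D}|\phi|.$$
The first inequality and Grötzsch's estimate give (a). The second gives (c).

For (b), take $g=z^2$ and split $q$ into its even and odd parts. By the second inequality, each part has at least the proportion $\frac12\underline\theta(A|U)$ of its mass in $g^{-1}A$. On this symmetric set, the mass of $q$ dominates that of either part.

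For (d), test with $dw^2$ in a Riemann coordinate centered at $x$ and apply Koebe. ∎

## 3. Puzzles and parapuzzles

### 3.1. Reduction to a slice

Suppose Theorem A fails. Then there is a Borel set $E$ of positive measure consisting of non-hyperbolic, finitely renormalizable polynomials. After removing a null set, its members have:

- no neutral cycles;
- simple critical points, with infinite and pairwise disjoint orbits;
- no escaping critical orbit of rational external angle.

We work locally, so that the critical points are holomorphic functions of the parameter.

For $f\in E$, choose a critical point $c_0\in J(f)$ for which
$$\mathcal C=\{c_0\}\cup(\operatorname{Crit}f\cap\omega(c_0))$$
is minimal under inclusion. One of the following holds:

- **(N)** $\omega(c_0)$ contains no critical point;
- **(R)** $\mathcal C\subset\omega(c)$ for every $c\in\mathcal C$.

Passing to a subset of positive measure, we fix $c_0$, $\mathcal C$, the alternative, the set $\mathcal J$ of Julia critical points, and a bound on the renormalization periods. We also fix a positive lower bound for the distance from the orbits of $f(\mathcal C)$ to the critical points outside $\omega(c_0)$. Put $b=\#\mathcal C$ and $D=2^b$.

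Near a density point of $E$, consider the following holomorphic functions:

- the Böttcher coordinate of a high iterate of each escaping critical point;
- the multiplier of each bounded attracting cycle;
- for each such cycle, the ratios of the Koenigs coordinates of the attracted critical points to that of one chosen attracted critical point.

This gives one function for each Fatou critical point. By Fubini's theorem, some smooth local level set $\Sigma$ meets $E$ in positive measure, and
$$\ell:=\dim\Sigma\ge\#\mathcal J.\tag{3.1}$$

Let $f_0\in E$ be a density point of $E\cap\Sigma$. Parametrize a small neighborhood in $\Sigma$ as $f_\lambda$, $\lambda\in\Lambda_0\subset\mathbb C^\ell$. We will shrink it finitely many times. After rescaling, $\Lambda_0\supset\Lambda_1\supset\Lambda_2$ are the balls of radii $4,3,1$ about $0$, and $\operatorname{Vol}$ is Lebesgue measure. We will reach a contradiction by proving that $\operatorname{Vol}(E\cap\Lambda_2)=0$. We usually omit $\lambda$ from the notation.

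### 3.2. The puzzle

By [KvS, Theorem 1.1 and §2], $f_0$ has a puzzle whose pieces shrink to points. Precisely, there is a closed forward invariant set $Z$ consisting of the exterior of an equipotential, finitely many closed discs in the bounded attracting basins, and finitely many preperiodic external and internal rays with their landing points. The components of $\mathbb C\setminus f_0^{-n}Z$, called *pieces of depth $n$*, are discs whose closures meet $J(f_0)$. Their diameters tend to zero as $n\to\infty$. Any two pieces are nested or disjoint.

Replacing $Z$ by a preimage, we may assume that $\operatorname{int}Z$ contains all Fatou critical points and that each piece contains at most one critical point.

On $\Sigma$, the conformal conjugacies near the attractors match the critical orbits. They therefore extend by pullback to an equivariant holomorphic motion of $Z$ over $\Lambda_0$, conformal on $\operatorname{int}Z$. This defines the puzzle for every $\lambda\in\Lambda_0$.

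Fix a large depth $m_0$. Let $Y_c$ be the piece of depth $m_0$ containing $c\in\mathcal J$, and put
$$Y=\bigcup_{c\in\mathcal J}Y_c,\qquad O=\bigcup_{c\in\mathcal J\setminus\mathcal C}Y_c.$$
For $\lambda\in E\cap\Lambda_0$, the orbits of $\mathcal C$ avoid $O\cup Z$.

**Lemma 3.1.** *There is $\delta_0>0$ such that, for every $\lambda\in\Lambda_0$ and every piece $P$ of depth zero:*

(a) *each component $U\subset P$ of the set of points whose orbits meet $Y$ satisfies $\operatorname{mod}(P\setminus U)\ge\delta_0$;*

(b) *the set $G$ of points that reach $Z$ without entering $Y$ satisfies $\underline\theta(G|P)\ge\delta_0$.*

*Proof.* First let $\lambda=0$. Call the finitely many points of $Z\cap J(f_0)$ vertices. For large $m_0$, the set $Y$ stays away from $Z$. The components $U$ are pieces of depth at least $m_0$, so they are uniformly small.

Away from the vertices, $J(f_0)$ is at positive distance from $Z$, and $G$ contains a neighborhood of $Z$. This gives (a), and the density hypothesis of (T4), away from the vertices. Near a periodic vertex, the sets $Z$ and $G$ and the family of components $U$ are invariant under the repelling return map. So the estimates propagate from a fundamental annulus. The other vertices are non-critical preimages of periodic ones.

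The motion of $Z$ lifts to $G$, and both conditions are quasiconformally invariant. They therefore persist on a small $\Lambda_0$. ∎

### 3.3. Nice sets and atoms

From now on an orbit is stopped when it enters $O$. A *pullback* of a piece $U$ is a piece mapped onto $U$ by an iterate without first entering $O$.

A *nice set* is a union $V=\bigcup_{c\in\mathcal C}V_c$ of pieces, with $c\in V_c\subset Y_c$, such that no forward image of a $V_c$ is properly contained in a component of $V\cup O$. Pullbacks of $V$ are pullbacks of its components.

Let $V$ be a nice set or a single piece. We use the following terms.

- A *landing domain* is a pullback of $V$ at the first time $t\ge0$ at which an orbit meets $V$.
- An *entry domain* is defined in the same way with $t\ge1$.
- A *return domain* is an entry domain contained in $V$. It is *central* if it contains a critical point.
- $LV$ is the union of the central return domains.
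- $m(V)$ is the infimum of the moduli of all return domains in their components of $V$.

A first entry passes through each critical point at most once, so it has degree at most $D$. Landing maps to a nice set are conformal. If $U'\subsetneq U$ are pullbacks of $V$, and $U$ maps to $V$ with degree $k$, then the image of $U'$ lies in a return domain. Hence
$$\operatorname{mod}(U\setminus U')\ge m(V)/k.\tag{3.2}$$

Suppose $V$ is nice at $\lambda$. Its *atom* $\Delta(V)$ is the component containing $\lambda$ of the open set of parameters in $\Lambda_0$ for which each $c\in\mathcal C$ lies in a piece of the same depth as $V_c$. Atoms are our parapuzzle pieces.

A piece is *stable* for $V$ if neither it nor any forward image is properly contained in a component of $V\cup O$. Landing domains are stable. So is any piece containing some $V_c$ or one of its forward images.

**Lemma 3.2.** *The set $X$ of points that never enter $V\cup O$ moves holomorphically and equivariantly over $\Delta(V)$. Almost every point of $X$ reaches $\operatorname{int}Z$. Stable pieces persist over $\Delta(V)$, with the same inclusions, images and degrees.*

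*Proof.* Put $X_0=Z$ and $X_{n+1}=f^{-1}X_n\setminus(V\cup O)$. The complementary components of $X_n$ are pieces, and they include all stable pieces of depth $n$. In particular, $X_n$ is connected.

Suppose $X_n$ moves holomorphically. If $V_c$ has depth at most $n$, its boundary moves with $X_n$, and $c$ cannot cross it. If it has larger depth, it misses $f^{-1}X_n$ throughout the atom. So $X_{n+1}$ never contains a critical point outside $\operatorname{int}Z$, and the motion lifts along paths.

The monodromy $\phi$ of a loop satisfies $f\circ\phi=f$ and fixes $Z$. Its fixed set is open and closed in $X_{n+1}$, so the monodromy is trivial.

Let $K=X\setminus\bigcup X_n$. A piece meeting $K$ maps to depth zero with degree bounded in terms of the depths of $V$. By Lemmas 3.1(b) and 2.1(b), a definite proportion of its area lies outside $K$. The unions of the pieces of depth $n$ meeting $K$ decrease to $K$, so $K$ has area zero. It follows that $\bigcup X_n$ is dense in $X$, and the $\lambda$-lemma completes the proof. ∎

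### 3.4. The recurrent case

In case (R), fix a deep pullback $I_0\ni c_0$ of $Y_{c_0}$ for $f_0$. Choose it so that its return times exceed both $m_0$ and our bound on renormalization periods. Shrink $\Lambda_0$ so that the puzzle persists to this depth.

The map from $I_0$ to depth zero sends each return domain into a component as in Lemma 3.1(a). Thus, uniformly on $\Lambda_0$,
$$m(I_0)\ge\delta_1,\qquad \underline\theta(\text{non-returning points}\mid I_0)\ge\delta_1>0.\tag{3.3}$$

Let $E^*\subset\Lambda_0$ be the set of parameters such that:

1. the orbits of $\mathcal C$ avoid $O\cup Z$;
2. each $c\in\mathcal C$ enters every piece containing a point of $\mathcal C$;
3. for each pullback $J\ni c_0$ of $I_0$, the orbit of $c_0$ visits a non-central return domain of $J$.

Then $E\cap\Lambda_0\subset E^*$. Indeed, if condition 3 failed, the polynomial-like map $LJ\to J$ would have connected Julia set, because $\mathcal C\subset\omega(c_0)$. This would be a renormalization of excessive period.

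Let $\Omega_m$ be the set of parameters for which all points of $\mathcal C$ lie in pieces of depth $m$. By Lemma 3.2, $E^*$ belongs to the $\sigma$-algebra generated by the components of the sets $\Omega_m$. We call this the *combinatorial $\sigma$-algebra*.

## 4. Bounds on entire atoms

In this section we are in case (R). For $\lambda\in E^*$, put $K_0=I_0$. Let $T$ be the first non-central return domain of $K_n$ visited by $c_0$, and let $K_{n+1}$ be the entry domain of $T$ containing $c_0$.

**Proposition 4.1.** *There is $\delta_2>0$ such that $m(K_n)\ge\delta_2$ at every parameter for which $K_0,\dots,K_n$ are defined.*

*Proof.* Write $f^{p_n}(K_{n+1})=K_n$. This map has degree at most $D^2$. Its intermediate images do not contain $c_0$, so return times to $K_{n+1}$ are at least $p_n$. During the transition, $K_{n+1}$ returns to $K_n$ at least twice. Hence $p_n\ge2p_{n-1}$.

It also follows that $f^{p_n}$ sends a $j$-fold return domain of $K_{n+1}$ into a $2j$-fold return domain of $K_n$. So every return domain of $K_{n+2}$ maps into a fourfold return domain of $K_n$.

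Put $k=2D^{14}$, let $n\ge k$, and set $w=\min_{j\le n+1}m(K_j)$. Suppose that $m(K_{n+2})<w$. Then some fourfold return domain $R$ of $K_n$ has $\operatorname{mod}(K_n\setminus R)<D^4w$.

The transition $g=f^t:K_n\to K_{n-k}$ has $t<2p_{n-1}$. So the first return of $R$ at a time $\ge t$ is its first or second return. Let $A'\supset R$ be the corresponding iterated return domain, and let $A\supset R$ be the domain of the next return. Put $B'=g(A')$ and $B=g(A)$. Then $B'$ is a landing domain of $K_n$, and
$$\deg(g|A')\le D^2,\qquad \operatorname{mod}(K_n\setminus A)<D^4w,\qquad \operatorname{mod}(B'\setminus B)\ge w/D.$$
Apply (3.2) to the successive landing domains of $K_{n-k},\dots,K_n$ containing $B$. This gives
$$\operatorname{mod}(K_{n-k}\setminus B)\ge kw/D=2D^{13}w.$$

These estimates contradict (T1), with $\eta=D^{-5}$, unless $D^4w>\varepsilon(D^{-5},D^{2k})$. Since $m(K_{j+1})\ge m(K_j)/D^2$ always holds, each new minimum of the sequence is bounded below. The first $k+2$ terms are controlled by (3.3). ∎

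Call a nice set *strict* if its components are pullbacks of $I_0$ and no $f^j(V_c)$ with $j\ge1$ is contained in $V$.

Let $\widehat V$ be strict, and suppose that $V=L\widehat V$ contains $\mathcal C$. Then $V$ is strict. Each $f(V_c)$, and each non-central return domain of $\widehat V$, maps conformally onto a component of $\widehat V$. Therefore each landing map to $V$ extends conformally onto a component of $\widehat V$, and
$$m(V)\ge\tfrac12\min_c\operatorname{mod}(\widehat V_c\setminus V_c)\ge\tfrac12m(\widehat V).\tag{4.1}$$

The *rank* of a landing domain of $V$ is the number of its visits to $\widehat V$ before it lands in $V$. Let $A_k(V)$ be the union of the landing domains of rank less than $k$.

**Definition.** A nice set $V$ is *$\delta$-good* if $V=L^3V_0$, where $V_0$ is strict and $m(V_0)\ge\delta$ throughout $\Delta(V)$.

**Lemma 4.2.** *Let $\lambda\in E^*$, and let $I\ni c_0$ be a pullback of $I_0$. There are strict sets $V^j$, $j\ge0$, such that*
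$$V^{j+2}=LV^j,\qquad V^{j+1}_c\subsetneq V^j_c.$$
*Each $V^j_c$ is a pullback of $I$ with degree bounded in terms of $b$ and $j$.*

*Proof.* For $0\le i\le2b^2$, let $T_i$ be the first non-central return domain of $L^iI$ visited by $c_0$. These are disjoint pullbacks of $I$ of bounded degree. So one of them, $T=T_i$, contains none of the first $2b$ entries into $I$ of any point of $\mathcal C$.

Let $t_c$ be the entry time of $c$ into $T$. Number the critical points by $l(c)\in\{1,\dots,b\}$ in order of decreasing $t_c$, breaking ties by a fixed rule. Follow the orbit of $c$ into $T$, then through the transition $T\to I$, and then through $2l(c)-2$ further returns to $I$. Let $V_c^0$ be the resulting pullback of $I$. Define $V_c^1$ with one more return.

We claim that $f^j(V_c^1)\not\subset V^0_{c'}$ for all $j\ge1$. Define the *order* of a pullback of $I$ as its number of visits to $I$ at positive times, up to and including the final one. A smaller pullback has at least the same order. Suppose the inclusion holds.

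- If $j\ge t_c$, the left side has order at most $\operatorname{ord}T+2b-1$. The right side has order greater than $\operatorname{ord}T+2b$.
- If $j<t_c$, then $t_{c'}=t_c-j$, so $l(c)<l(c')$. The two pieces have the same visits until they reach $T$. Since $2l(c)-1<2l(c')-2$, the left side again has smaller order.

Both cases are impossible. Hence $V^0$ and $V^1$ are strict, and $(LV^0)_c\subsetneq V_c^1$. Finally, $L$ preserves proper componentwise inclusion and at most doubles the maximal degree. ∎

By (3.2), $m(V^j)\ge m(I)/C$ for $j\le7$. Every piece used to construct $V^6$ is stable for $V^6$. By Lemma 3.2, the construction with a fixed index $i$ therefore gives the same sets throughout $\Delta(V^6)$. The same holds for the construction of $K_n$. We conclude:

> **(4.2)** For a fixed $I$ and its continuation, or for $I=K_n$ with $n$ fixed, the atoms $\Delta(V^6)$ overlap at most $2b^2+1$ times. If $I=K_n$, then $V^6$, and $V^7$ wherever it is defined, are $\delta$-good with $\delta$ independent of $n$ and $\lambda$.

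Let $J\ni c_0$ be a pullback of $I_0$. The landing domains of $J$ containing the points of $\mathcal C$ form a nice set, whose atom we denote by $\Delta(J)$. These atoms are nested or disjoint. Call $\lambda\in E^*$ *$M$-large* if it lies in some $\Delta(J)$ on all of which $m(J)\ge M$. This condition belongs to the combinatorial $\sigma$-algebra.

**Lemma 4.3.** *Given $\delta$ and $M$, there is $k$ with the following property. If $V$ is $\delta$-good and $\lambda\in E^*\cap\Delta(V)$ is not $M$-large, then $f(c)\in A_k(V)$ for all $c\in\mathcal C$.*

*Proof.* Write $V=L\widehat V$, and suppose $f(c)$ lands in $V$ with rank at least $k$. Its orbit determines pieces $T_0\supsetneq\dots\supsetneq T_k$. Here $T_0$ is a component of $\widehat V$, and $T_i$ maps conformally to $\widehat V$ by $i$ non-central returns.

Let $J$ be the entry domain of $T_k$ containing $c_0$. Then $J\subset V$ and $\Delta(J)\subset\Delta(V)$. The map $J\to T_k\to\widehat V$ has degree at most $D$, and its intermediate images miss $J$. So it sends any return domain of $J$ to a piece $R$ that later lands in $T_k$.

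The landing domains of $T_0,\dots,T_k$ containing $R$ are strictly nested pullbacks of $\widehat V$ of degree at most $D$. By (3.2), $R$ has modulus at least $k\,m(\widehat V)/D$ in $\widehat V$. Thus $m(J)\ge k\delta/(4D^2)$. This argument applies throughout $\Delta(J)$. ∎

## 5. Uniform transversality

Let $V$ be nice, and put $V_c=Y_c$ for $c\in\mathcal J\setminus\mathcal C$. For $c\in\mathcal J$, write $W_c=f(V_c)$ and $v_c=f(c)$. Let $W$ be the formal disjoint union of the $W_c$.

If $x\in W$ first lands in $V\cup O$ at a point $y\in V_c$, put $S(x)=f(y)\in W_c$. This defines a partial holomorphic map of $W$ to itself. Its push-forward $S_*$ on integrable quadratic differentials has norm at most one. The adjoint of $S_*$ is the pullback $S^*$ on Beltrami differentials, taken to be zero where $S$ is undefined. Put
$$Q=\bigoplus_cQ(W_c),\qquad \widehat Q=\bigoplus_cQ(W_c,v_c),$$
with the $L^1$ norm. Then $S_*Q\subset\widehat Q$.

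For a Beltrami differential $\mu=(\mu_c)$ on $W$, define $\widetilde\mu$ on $\mathbb C$ as follows. It equals $f^*\mu_c$ on $V_c$, is pulled back to the landing domains, and vanishes on $X$. Then $\widetilde\mu|W_c=(S^*\mu)_c$.

**Proposition 5.1.** *For every $\delta>0$ there is $\eta>0$ such that, for every $\delta$-good $V$ and every $\lambda\in\Delta(V)$,*
$$\|q-S_*q\|\ge\eta\|q\|\qquad(q\in\widehat Q).$$

We need two lemmas.

**Lemma 5.2.** *Let $H_n:U_n\to U_n'$ be proper maps of discs with bounded degree. Suppose $H_n$ takes the value $H_n(x_n)$ at least $k\ge2$ times within bounded hyperbolic distance of $x_n$. Let $\nu_n,\nu_n'$ be Beltrami differentials with $\|\nu_n-H_n^*\nu_n'\|_\infty\to0$.*

*Suppose that, in Riemann coordinates centered at $x_n$, we have $\nu_n\to\bar p/|p|$ in measure, where $p\ne0$ is a meromorphic quadratic differential on $\mathbb D$ with at most one pole, which is simple. Then $p$ has at least $k-2$ zeros.*

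*Proof.* We may assume that $p$ has finitely many zeros. In Riemann coordinates, a subsequence of $H_n$ converges to a Blaschke product $B$ of degree $k'\ge k$.

The pullbacks of $p$ by the local inverse branches of $B$ have the same line field, so their ratios are positive constants. Hence $P=B_*p$ satisfies $B^*P=ap$ for some $a>0$. By Riemann–Hurwitz,
$$\deg\operatorname{div}p=k'\deg\operatorname{div}P+2(k'-1).$$
This number is at least $-1$ and is congruent to $-2$ modulo $k'$. It is therefore at least $k'-2$. ∎

Let $V=V_3$ be $\delta$-good, with $V_i=L^iV_0$. Suppose $x$ has successive visits to $V$ at times $0\le t_1<\dots<t_j$. Let $U^j\ni x$ be the pullback of $V$ at time $t_j$, and let $d_j$ be its degree.

Continue the orbit to its next entry into $V_2$, and then to its next entry into $V_1$. Let $H$ be the resulting iterate, and let $\widehat U^j\ni x$ be the pullback of $V_0$ under $H$. Note that $\deg(H|U^j)=4d_j$.

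**Lemma 5.3.** *At most $j+3$ pieces in the orbit of $\widehat U^j$, before the last one, meet $V$. Consequently,*
$$\deg(H|\widehat U^j)\le2^{j+3},\qquad \operatorname{mod}(\widehat U^j\setminus U^j)\ge2^{-j-3}\delta.$$
*If $j\ge3$, then $\widehat U^j\subset U^{j-2}$.*

*Proof.* Let $i\le2$. A piece that meets $V_{i+1}$ and maps into $V_i$ at a positive time lies in $V_{i+1}$. So, going backwards along the orbit, the third piece that meets $V$ is contained in $V$, and so is every further one that meets $V$. These times are visits of $x$ to $V$, and there are at most $j+1$ such visits before the final time. ∎

*Proof of Proposition 5.1.* Suppose there is a sequence of examples with $\|q\|=1$ and $\eta_n=\|q-S_*q\|\to0$. We mostly omit the index $n$.

**Step 1: the mass stays over $\mathcal C$.** We have $\|q-S_*^jq\|\le j\eta_n$. So the set where $S^j$ is undefined has $|q|$-mass at most $j\eta_n$.

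For $c\notin\mathcal C$, pull the set $G$ of Lemma 3.1(b) back to $W_c$ from depth zero. The iterate $S^{m_0+1}$ is undefined on this pullback. By Lemma 2.1(b,c),
$$\int_{W_c}|q|\le C\|q-S_*q\|\qquad(c\notin\mathcal C).\tag{5.1}$$
Choose $j_n\to\infty$ with $j_n^2\eta_n\to0$. The set $G_n$ of points that visit $V$ at least $j_n$ times before entering $O$ then has mass tending to one.

**Step 2: an almost invariant line field.** Put $\sigma=\bar q/|q|$, and set
$$\mu=j_n^{-1}\sum_{j<j_n}(S^*)^j\sigma,\qquad \nu=\widetilde\mu.$$
Then $\|\mu-S^*\mu\|_\infty\le2/j_n$. Thus $f^*\nu=\nu$ outside $V\cup O$, and $|f^*\nu-\nu|\le2/j_n$ everywhere.

Also $|\nu|\le1$ and $\int_W\nu q\to1$. Therefore the function $e=|\nu-\sigma|+1_{W\setminus G_n}$ satisfies $\int e|q|\to0$.

**Step 3: a limit.** Choose $c\in\mathcal C$ such that $W_c$ has mass at least $1/(2b)$. Fix $R$ large in terms of $\delta$. Averaging over centers with respect to hyperbolic area gives concentric hyperbolic balls $B_1\subset B_R$ in $W_c$, of radii $1$ and $R$, such that
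$$\int_{B_R}|q|\le C\int_{B_1}|q|,\qquad \int_{B_R}e|q|=o\Big(\int_{B_1}|q|\Big).$$
Use a Riemann coordinate at their center, and normalize $q$ on $B_1$. A subsequence converges on $B_R$ to a differential $q_\infty\ne0$ with at most one pole, which is simple. Moreover, $e\to0$ in measure there.

By the maximal inequality, we can choose $x_n\in G_n$ with two properties:

- $x_n$ converges to a point of $B_1$ that is neither a zero nor a pole of $q_\infty$;
- the averages of $e1_{B_{R-1}}$ over all round discs centered at $x_n$ tend uniformly to zero.

Form the pieces $U^j$ at $x_n$. The piece $U^1$ has definite modulus in $W_c$, so it lies in $B_{R/2}$. Pass to a subsequence along which each $d_j$ is eventually constant.

We claim that, for some fixed $j\ge3$, a neighborhood of the limit of $U^{j-2}$ contains fewer than $4d_j-2$ zeros of $q_\infty$. If $d_j\to\infty$, this is clear. Otherwise $\sum1/d_j=\infty$. By (3.2), the pieces $U^j$ then become uniformly small as $j\to\infty$, and they avoid the zeros.

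Apply Lemma 5.2 to $H$ on $\widehat U^j$, with $k=4d_j$. Lemma 5.3 gives the bounds on degree and modulus, and also $\|\nu-H^*\nu\|_\infty\to0$ on $\widehat U^j$.

If the conformal radius of $\widehat U^j$ at $x_n$ stays bounded below, the limit line field is that of a conformal pullback of $q_\infty$. If it tends to zero, the choice of $x_n$ and Koebe show that the limit is the line field of a conformal pullback of a constant differential. In either case there are fewer than $k-2$ zeros, a contradiction. ∎

### Tangent vectors

Take a holomorphic disc in $\Delta(V)$, with parameter $t$ and tangent vector $u$ at its center. For each $c$, extend the motion of $\partial W_c\cup\{v_c\}$ to a motion $h_t^c$ of $\overline W_c$. Lift it to $V_c$ and pull it back to the landing domains. Together with the motion of $X$, this gives a holomorphic motion $h_t$ of the plane.

If $\mu(t)$ is the Beltrami differential of $(h_t^c)$, then that of $h_t$ is $\widetilde{\mu(t)}$, by Lemma 3.2. Define
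$$\tau(u)\in\widehat Q^{\,*},\qquad \tau(u)(q)=\int\mu'(0)\,q.$$
This depends only on the infinitesimal motion of the sets $\partial W_c\cup\{v_c\}$, and it is linear in $u$. Since $h_t=h_t^c$ on $\partial W_c$,
$$\tau(u)(q-S_*q)=0\qquad(q\in Q).\tag{5.2}$$
Writing $|u|_\Delta$ for the Kobayashi length in $\Delta=\Delta(V)$, we have
$$|u|/C\le\|\tau(u)\|\le|u|_\Delta.\tag{5.3}$$
The second inequality is the Schwarz lemma. For the first, note that $\partial_th_t|_{t=0}$ near $\infty$ is obtained by applying $\tau(u)$ to push-forwards of the Cauchy kernel. This vector field determines $u$ through the conjugacy equation.

**Lemma 5.4.** *In case (R), $E^*$ contains no ball. In case (N), there is no ball on which the orbit of $v_{c_0}$ avoids $Y\cup Z$.*

*Proof.* Suppose there is such a ball. On it, the orbits of $\mathcal C$ avoid $O\cup Z$. Let $K$ be the set of all points avoiding $O\cup Z$. We first show that $K$ has no interior and carries no invariant line field.

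In case (N), pieces meeting $K$ map to depth zero with bounded degree. So $K$ is null, as in Lemma 3.2.

In case (R), Lemma 3.2 shows that almost every $x\in K$ lands in all the good sets constructed from the $K_n$. By Proposition 4.1 and (3.2), the pieces around $x$ shrink to $x$. In particular, so do the corresponding pieces $\widehat U^1$. If $x$ were a Lebesgue point of an invariant line field, Lemma 5.2 with $k=4$ would give a contradiction.

Consequently the motion in Lemma 3.2 and the construction of $\tau$ work on this ball with $V=\varnothing$ and $W=\bigsqcup_{c\notin\mathcal C}W_c$. Indeed, $h_t$ is a conjugacy off $O$, so its Beltrami differential vanishes on $K$.

By (5.1), the operator $1-S_*:Q\to\widehat Q$ is bounded below. Since $\|S_*\|\le1$, so is $1-aS_*$ for every $a\in[0,1]$. The index of a semi-Fredholm operator is invariant under homotopy. So the cokernel of $1-S_*$ has dimension $\dim\widehat Q/Q=\#\mathcal J-b$.

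Now (5.2) and the injectivity of $\tau$ give $\ell\le\#\mathcal J-b$. This contradicts (3.1). ∎

**Proof of Theorem A in case (N).** This is the non-recurrent situation of [As]. The set of points avoiding $Y\cup Z$ is null and has a holomorphic motion $h_\lambda$ over $\Lambda_0$. For $\lambda\in E$ it contains $v_{c_0}(\lambda)$.

By Lemma 5.4, $v_{c_0}(\lambda)-h_\lambda(v_{c_0}(0))$ is not identically zero. The same is then true on almost every complex line through $0$. On such a line, extend the motion to the plane. By (T2), $\lambda\mapsto h_\lambda^{-1}(v_{c_0}(\lambda))$ is non-constant and locally quasiregular, so preimages of null sets are null. Hence $\operatorname{Vol}(E\cap\Lambda_0)=0$. ∎

From now on we are in case (R).

## 6. Bounded geometry of atoms

On an atom, let $B(\lambda,r)$ denote a Kobayashi ball. Let $\mathcal H$ be the $2\ell$-dimensional Hausdorff measure of the Kobayashi distance.

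**Proposition 6.1.** *Given $\delta$, there are $C,\kappa,\rho>0$ and $s\in(0,1/8)$ with the following properties. Let $V$ be $\delta$-good, let $\Delta=\Delta(V)$, and let $\lambda\in\Delta\cap\Lambda_1$.*

(a) *There is a holomorphic embedding $\Psi:\mathbb D^\ell\to\Delta$ with $\Psi(0)=\lambda$ and $\Psi(\frac12\mathbb D^\ell)\supset B(\lambda,20s)$. It is $C$-bi-Lipschitz from the Euclidean to the Kobayashi distance.*

(b) *Let $c\in\mathcal C$, and let $A$ be a union of landing domains of $V$, or the complement of such a union. Let $a(r)$ be its density in $D(v_c,r\operatorname{dist}(v_c,\partial W_c))$ at $\lambda$. Then*
$$C^{-1}a(\rho)^{1/\kappa}\le\mathcal H\{\lambda'\in B(\lambda,s):v_c(\lambda')\in A(\lambda')\}\le C\,a(1/2)^\kappa.$$

*Proof.* **Step 1: an equation for nearby polynomials.** Apply (T3) on each component of $W$, and put
$$F(\mu)=\Phi(\mu)-\Phi(S^*\mu).$$
This map is bounded and holomorphic on the unit ball. By Proposition 5.1 and Hahn–Banach, $DF(0)$ is onto, and preimages can be chosen with uniformly bounded norm.

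Suppose $F(\mu)=0$. Let $h=z+O(1/z)$ have Beltrami differential $\widetilde\mu$. Let $h^c$, normalized in the same way, have differential $\mu_c$ on $W_c$ and $\widetilde\mu$ elsewhere. The equation says that $h^c=h$ outside $W_c$. So the formulas
$$g=h^c\circ f\circ h^{-1}\ \text{ on }h(V_c),\qquad g=h\circ f\circ h^{-1}\ \text{ elsewhere}$$
define a monic centered polynomial. The map $h$ is a conformal conjugacy on $\operatorname{int}Z$, so $g\in\Sigma$ when $\mu$ is small.

Along a continuous family of small solutions starting at $0$, the map $h$ agrees with the motion of $Z$, by uniqueness of lifts. It therefore sends stable pieces to pieces of the same depth, and $g\in\Delta$.

**Step 2: solving the equation.** Let $\nu_1,\dots,\nu_\ell\in\ker DF(0)$ be uniformly bounded. On a polydisc of uniform size there is a holomorphic solution
$$\mu(t)=\sum t_i\nu_i+O(|t|^2)$$
of $F=0$.

To see this, work in the Banach spaces of absolutely summable power series in $t$. Lifting coefficient by coefficient shows that $DF(0)$ is onto between these spaces, with the same bound. The remainder $F-DF(0)$ has Lipschitz constant $O(r)$ on the ball of radius $r$. Start at $r\sum t_i\nu_i$, and repeatedly subtract a bounded preimage of the error. For a small fixed $r$ the process converges geometrically, and the corrections have no constant or linear terms.

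By Step 1 we obtain a holomorphic map $\Psi$ into $\Delta$. The functional $\tau(\partial_i\Psi(0))$ is represented by $\nu_i$.

**Step 3: proof of (a).** Choose a basis $u_i$ of unit vectors for the norm $\|\tau(\cdot)\|$ whose dual basis also has norm one. Represent $\tau(u_i)$ by $\nu_i$ of norm one. By (5.2), $\nu_i\in\ker DF(0)$. By (5.3), $\partial_i\Psi(0)=u_i$.

The motion of the curves $\partial V_c$ is single-valued on $\Delta$. By (T3), it defines a bounded holomorphic map from $\Delta$ to the product of their Bers spaces. The derivative of this map at $\lambda$ corresponds to $\tau$, because $f_*:Q(V_c)\to Q(W_c,v_c)$ has the isometric right inverse $\frac12f^*$.

Extending the dual basis by Hahn–Banach, we obtain a uniformly bounded holomorphic map $\xi:\Delta\to\mathbb C^\ell$ with $D(\xi\circ\Psi)(0)=\mathrm{id}$. By the Schwarz lemma applied to $\Psi$ and $\xi$, the map $\Psi$ is bi-Lipschitz on a polydisc of uniform size. The Kobayashi distance is a path metric, so the image contains a ball of uniform radius. Rescaling gives (a).

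**Step 4: proof of (b).** Use an affine coordinate in which $v_c=0$ and $1$ is a nearest point of $\partial W_c$. The residue at $v_c$ is then a uniformly bounded functional on $\widehat Q$. By Proposition 5.1 there is a uniformly bounded $\nu^*$ such that
$$\int\nu^*(q-S_*q)=\operatorname{Res}_{v_c}q\qquad(q\in\widehat Q).$$
In particular, $\nu^*\in\ker DF(0)$. Put
$$H_t(z)=\frac{h_t(z)-h_t(0)}{h_t(1)-h_t(0)},\qquad y(t)=\frac{h^c_t(0)-h_t(0)}{h_t(1)-h_t(0)}.$$
The function $y$ is uniformly bounded and holomorphic. The Cauchy–Pompeiu formula gives
$$\partial_1y(0)=-\frac1\pi\int_{W_c}\frac{\nu_1-S^*\nu_1}{z}\,dA.$$
If necessary, add a small fixed multiple of $\nu^*$ to $\nu_1$. This preserves (a) and ensures $|\partial_1y(0)|\ge1/C$.

Put $\chi(t)=H_t^{-1}(y(t))$. The event in (b) occurs at $\Psi(t)$ exactly when $\chi(t)\in A(\lambda)$.

Hölder continuity and Cauchy's estimate give $|\partial_tH_t(z)|\le C|z|^{1/2}$ for small $t$ and $z$. So $t_1\mapsto y(t)-H_t(z)$ has derivative close to $\partial_1y(0)$, and is injective. By (T2), the restrictions of $\chi$ to small discs in the $t_1$-direction are uniformly quasiconformal embeddings of definite diameter.

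By Rouché's theorem, their images contain a fixed disc $D(0,\rho)$ when $t_2,\dots,t_\ell$ are small enough. Area distortion for these maps and their inverses, followed by Fubini's theorem, gives (b). ∎

**Corollary 6.2.** *If, in addition, $\overline\theta(A|W_c)\le\theta$ throughout $\Delta$, then*
$$\operatorname{Vol}\{\lambda\in\Delta\cap\Lambda_1:v_c\in A\}\le C\theta^\kappa\operatorname{Vol}\Delta.$$

*Proof.* In a chart, volume has density $|\det D\Psi|^2$, which is plurisubharmonic. Its supremum over $B(\lambda,s)$ is therefore at most $C\operatorname{Vol}B(\lambda,2s)$. By Proposition 6.1(b) and Lemma 2.1(d), the part of our set in $B(\lambda,s)$ has volume at most $C\theta^\kappa\operatorname{Vol}B(\lambda,2s)$.

Sum over a maximal $s$-separated subset of $\Delta\cap\Lambda_1$. By (a), the doubled balls have bounded overlap. ∎

## 7. Large moduli are unlikely

**Proposition 7.1.** *The volume of the set of $M$-large parameters in $E^*\cap\Lambda_1$ tends to zero as $M\to\infty$.*

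*Proof.* The maximal atoms $\Delta(J)$ on which $m(J)\ge M$ are disjoint. Apply Lemma 4.2 in each of them, with $I=J$. By (4.2), it suffices to prove that
$$\operatorname{Vol}(E^*\cap\Lambda_1\cap\Delta)\le o(1)\operatorname{Vol}\Delta$$
uniformly over the resulting atoms $\Delta=\Delta(V^6)$.

Put $\mathcal V_n=V^{6+2n}$ for $n\ge-3$, so that $\mathcal V_{n+1}=L\mathcal V_n$. Say that a parameter *fails at stage $n\ge0$* if $v_c\in A_8(\mathcal V_n)$ for some $c\in\mathcal C$. The parameters of $E^*\cap\Delta$ that have not failed before stage $n$ lie in disjoint atoms $\Delta(\mathcal V_n)\subset\Delta$. Call these atoms *surviving*.

**Growth of moduli.** A landing domain of rank at least eight in $f(\mathcal V_{n,c})$ has modulus at least $8m(\mathcal V_{n-1})$ there. Pulling back by $f$ and using (4.1), we obtain
$$m(\mathcal V_{n+1})\ge2m(\mathcal V_{n-1})$$
throughout each surviving atom. Thus $m(\mathcal V_n)\ge2^{n/2}M/C$. For large $M$, all the $\mathcal V_n$ with $n\ge0$ are therefore $1$-good. By Lemma 2.1(a),
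$$\overline\theta(\mathcal V_{n+1}|\mathcal V_{n,c})\le\varepsilon_n:=16\exp(-2^{n/2}M/C)\le1/32.$$

The landing domains of any one rank have disjoint conformal extensions. So $\overline\theta(A_8(\mathcal V_n)|f(\mathcal V_{n,c}))\le8\varepsilon_{n-1}$. By Corollary 6.2, the parameters in $E^*\cap\Lambda_1\cap\Delta$ that ever fail have volume at most
$$C\sum_{n\ge0}\varepsilon_{n-1}^\kappa\operatorname{Vol}\Delta=o(1)\operatorname{Vol}\Delta.$$

**Parameters that never fail.** Let $a_n$ be the minimum over $c$ of
$$\underline\theta(\text{points not returning to }\mathcal V_n\mid\mathcal V_{n,c}).$$
By (3.3) and Lemma 2.1(b), $a_0$ has a positive lower bound on $\Delta$. This bound may depend on $\Delta$.

Consider a component of $\mathcal V_n$ together with all its iterated non-central return domains. Each maps conformally onto a component of $\mathcal V_n$. In each, the preimage of $\mathcal V_{n+1}$ has relative $|q|$-mass at most $\varepsilon_n$, and the preimage of the non-returning set has relative mass at least $a_n$. The latter preimages are pairwise disjoint. Summing gives
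$$\overline\theta(\text{points landing in }\mathcal V_{n+1}\mid\mathcal V_{n,c})\le\frac{\varepsilon_n}{a_n+\varepsilon_n}.\tag{7.1}$$
By Lemma 2.1(b),
$$a_{n+1}\ge\frac{a_n}{4(a_n+\varepsilon_n)}\ge\min\Big(\frac85a_n,\frac15\Big).$$
So $a_n\ge1/5$ for all large $n$, uniformly over the surviving atoms in $\Delta$.

For parameters in $E^*$, the critical values of $\mathcal C$ land in $\mathcal V_{n+1}$. By (7.1) and Corollary 6.2, those in $\Lambda_1$ that never fail have volume at most $C\varepsilon_n^\kappa\operatorname{Vol}\Delta$ for every large $n$. They form a null set. ∎

## 8. Large moduli occur almost surely

For a nice set $V$, define its *shape function* on $\Delta(V)$ by
$$\varphi_V=\sum_{c\in\mathcal C}\log\frac{\operatorname{diam}V_c}{\operatorname{rad}(V_c,c)}\ge0,$$
where $\operatorname{rad}$ is the conformal radius.

**Lemma 8.1.** *Let $V^{(n)}$ be $\delta$-good, and let $\gamma_n:\mathbb D\to\Delta(V^{(n)})\cap\Lambda_1$ be holomorphic. Suppose that $u_n=\gamma_n'(0)\to0$ in $\mathbb C^\ell$, and that $\varphi_{V^{(n)}}\circ\gamma_n$ converges locally uniformly to a finite constant. Then $|u_n|_{\Delta(V^{(n)})}\to0$.*

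*Proof.* Put $\tau_n=\tau(u_n)$, so $\|\tau_n\|\le1$. By the proof of Proposition 6.1(a), it suffices to show that $\|\tau_n\|\to0$. Suppose instead that these norms are bounded below.

For $c\notin\mathcal C$, the pair $(W_c,v_c)$ moves over all of $\Lambda_0$. So the norm of $\tau_n$ on that summand is $O(|u_n|)$, which tends to zero.

**Step 1: $\tau_n$ tends weakly to zero.** Fix $c\in\mathcal C$. Normalize the motions over $\gamma_n$ affinely, so that they fix $c=0$ and a boundary point of $V_c$ that is farthest from $c$ at $t=0$. Pass to a limit motion. The shapes are bounded, so the pointed domains converge in the Carathéodory sense to domains $(U_t,0)$ carried by this motion.

Let $F_t$ be the image of $\widehat{\mathbb C}\setminus U_t$ under $1/z$, with induced motion $k_t$. Then
$$-\log\operatorname{rad}(U_t,0)=\log\operatorname{cap}F_t=\sup_\omega\iint\log|k_t(x)-k_t(y)|\,d\omega\,d\omega,$$
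where $\omega$ ranges over probability measures on $F_0$. This function is subharmonic in $t$, as is the limit of the logarithm of the diameter. The sum of all these functions is constant, so each is harmonic.

Take $\omega$ to be the equilibrium measure of $F_0$. Its double integral is a harmonic minorant of $\log\operatorname{cap}F_t$, with equality at $0$, and hence everywhere. So $(k_t)_*\omega$ is the equilibrium measure of $F_t$.

The Green function is therefore pluriharmonic jointly in $t$ and the point. Hence the Riemann maps of $U_t$ can be chosen holomorphic in $t$. (This is a version of Yamaguchi's rigidity theorem.) In these coordinates the motion preserves $\mathbb D$, so its boundary values are constant in $t$.

Thus, in Riemann coordinates centered at the critical points, the boundary motions of the $V_c$ tend to the trivial motion. It follows that $\tau_n\to0$ weak-$*$, whether regarded on $Q(V_c)$ or on $Q(W_c,v_c)$.

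**Step 2: almost extremal differentials tend locally to zero.** Suppose $q_n$ is bounded, $\tau_n(q_n)=\|\tau_n\|\|q_n\|+o(1)$, and $q_n\to q$ locally in these coordinates. Then
$$\tau_n(q)\to0,\qquad \|q_n-q\|=\|q_n\|-\|q\|+o(1).$$
Applying $\tau_n$ to $q_n-q$ shows that $q=0$.

Choose almost extremal $q_n\in Q(W_{c'},v_{c'})$ of norm one, with $c'\in\mathcal C$. Their residues tend to zero in Riemann coordinates. So we may assume that they have no pole.

Let $P_n$ be the push-forward of $q_n$ to $V$ by the landing maps. By (5.2), $\|P_n\|\to1$ and $P_n$ is almost extremal on each component. Choose a component $V_c$ on which $P_n$ has mass at least $1/(2b)$. By the preceding argument, $P_n\to0$ locally in the Riemann coordinate of $V_c$.

**Step 3: a contradiction.** Rescale so that $\operatorname{diam}V_c=1$. Then $V_c$ contains a disc of definite radius about $c$. Write $V=L\widehat V$. The component $\widehat V_c$ contains the $2r$-neighborhood of $V_c$, for some fixed $r>0$.

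Each inverse landing branch $\psi:V_c\to W_{c'}$ extends conformally to $\widehat V_c$, with values in $W_{c'}$. Let $q_n^\sharp(y)$ be the average of $|q_n|$ over the hyperbolic ball of a fixed large radius about $y$ in $W_{c'}$. Koebe and the mean value inequality give
$$|\psi^*q_n|\le C\int_{\psi(V_c)}q_n^\sharp$$
on the $r$-neighborhood of $V_c$.

The domains $\psi(V_c)$ are disjoint, and $\int q_n^\sharp\le C$ by Fubini. So the $P_n$ extend holomorphically, with a uniform bound, to these connected neighborhoods. They tend to zero near $c$, and hence uniformly on $V_c$. This contradicts the lower bound on their mass. ∎

**Proposition 8.2.** *For every $M$, almost every parameter in $E^*\cap\Lambda_2$ is $M$-large.*

*Proof.* Let $E'$ be the set of parameters in $E^*$ that are not $M$-large. Suppose $\operatorname{Vol}(E'\cap\Lambda_2)>0$. Take $\delta$ from (4.2) and $k$ from Lemma 4.3. Constants may now depend on $M$ and $E'$.

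**Step 1: long chains of balls almost filled by $E'$.** The set $E'$ belongs to the combinatorial $\sigma$-algebra. Given $\varepsilon>0$, it therefore differs by volume less than $\varepsilon$ from a union $\mathcal U$ of components of some $\Omega_m$.

Cover $E'\cap\mathcal U$ by the atoms $\Delta(V^6)\subset\mathcal U$ constructed from $K_N$, with $N>\max(m,1/\varepsilon)$. They have bounded overlap. So, for small $\varepsilon$, one of them satisfies
$$\operatorname{Vol}\Delta+\varepsilon^{-1}\operatorname{Vol}(\Delta\setminus E')\le C\operatorname{Vol}(\Delta\cap\Lambda_2).$$

A *chain* is a sequence in $\Delta\cap\Lambda_1$ whose consecutive points are at Kobayashi distance less than $s$. Let $N_j(x)$ be the union of the balls $B(\lambda,5s)$ over all $\lambda$ reachable from $x$ in at most $j$ steps.

Let $x$ range over a maximal $s$-separated subset of $\Delta\cap\Lambda_2$. By Proposition 6.1(a), the sets $N_j(x)$ overlap at most $C_j$ times. Hence some $x$ satisfies
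$$\operatorname{Vol}N_j(x)+\varepsilon^{-1}\operatorname{Vol}(N_j(x)\setminus E')\le C_j\operatorname{Vol}B(x,s).$$

Divide the volume densities $|\det D\Psi|^2$ by $\operatorname{Vol}B(x,s)$. By the mean value inequality, they are at most $C_j$ on the balls of radius $4s$ along these chains. The first is bounded below at some point of $B(x,s)$. Their logarithms are pluriharmonic, so Harnack's inequality propagates a lower bound along each chain. Thus
$$\mathcal H(B(\lambda,s)\setminus E')\le C_j\varepsilon$$
for every $\lambda$ reachable in at most $j$ steps.

Let $\varepsilon\to0$, and let $j\to\infty$ slowly. We obtain atoms $\Delta_n$ whose depths tend to infinity, points $x_n\in\Delta_n\cap\Lambda_2$, and integers $j_n\to\infty$, such that
$$\mathcal H(B(\lambda,s)\setminus E')\to0\tag{8.1}$$
uniformly over all $\lambda$ reachable from $x_n$ in at most $j_n$ steps.

**Step 2: bounded shape along the chains.** Let $G$ be the complement of $A_k(V^6)$. By Lemma 4.3, $v_c\notin G$ on $E'$ for every $c\in\mathcal C$. Let $\lambda$ be reachable, put $W_c=f(V^6_c)$, and choose units so that $\operatorname{dist}(v_c,\partial W_c)=1$. By (8.1) and Proposition 6.1(b),
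$$\operatorname{area}(G\cap D(v_c,\rho))\to0.\tag{8.2}$$

By (3.2), the components of $V^6$ have definite modulus in those of $V^5$, and hence in those of $V^4$. The set $V^5\setminus V^6$ consists of non-central return domains of $V^4$ and points that do not return to $V^4$. Applying Lemma 2.1(a) at $k$ successive returns gives
$$\underline\theta(G|U)\ge\eta(k,\delta)>0$$
for every landing domain $U$ of $V^5$.

Suppose $D(v_c,r)$ is not contained in a single such domain. Then every point of $D(v_c,r)\setminus G$ lies in a landing domain of $V^5$, within distance $2r$ of its boundary. Lemma 2.1(d) and the maximal inequality give
$$\operatorname{area}(G\cap D(v_c,Cr))\ge r^2/C.$$
For $r=\rho/C$, this contradicts (8.2) when $n$ is large.

So $V^7=LV^5$ is defined at $\lambda$, and $f(V_c^7)\supset D(v_c,r)$. This piece has definite modulus in $W_c$, so its diameter is bounded. Pulling back by the simple critical point gives
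$$0\le\varphi_{V^7}(\lambda)\le C_0$$
at every reachable parameter.

**Step 3: the maximum principle.** Put $\psi(\lambda)=\varphi_{V^7}(\lambda)-C_0|\lambda|$. Start at $x_n$. As long as it is possible, take a step of length less than $s$ that increases $\psi$ by more than $j_n^{-1/2}$.

Along this chain $\psi\ge-C_0$, so $|\lambda|\le2$. The balls of radius $s$ about its points therefore lie in $\Lambda_1$. The process stops after $O(\sqrt{j_n})$ steps, at a point $\lambda_n$ with
$$\psi\le\psi(\lambda_n)+j_n^{-1/2}\quad\text{on }B(\lambda_n,s).$$
By Step 2, this connected ball lies in a single atom $\Delta(V^7)\subset\Delta_n$.

Let $\Psi_n$ be the charts of $\Delta_n$ at $\lambda_n$, restricted to a fixed polydisc that they map into $B(\lambda_n,s)$. The functions $\varphi_{V^7}\circ\Psi_n$ are equicontinuous by the $\lambda$-lemma. Pass to limits
$$\Psi_n\to\Psi_\infty,\qquad \varphi_{V^7}\circ\Psi_n\to\varphi_\infty.$$
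As in Lemma 8.1, $\varphi_\infty$ is plurisubharmonic. The function $\varphi_\infty-C_0|\Psi_\infty|$ attains its maximum at $0$.

The map $\Psi_\infty$ has rank less than $\ell$ everywhere. Otherwise some fixed Euclidean ball would lie in $\Delta_n$ for all large $n$, and it would meet $E'$ by (8.1). This ball would lie in a single component of every $\Omega_m$, and hence in $E^*$. That contradicts Lemma 5.4.

So the fiber of $\Psi_\infty$ through $0$ has positive dimension at $0$. Choose a non-constant holomorphic disc through $0$ in this fiber. By the maximum principle, $\varphi_\infty$ is constant on it. Recenter it at a point where its derivative is non-zero, and call the resulting disc $\gamma$.

The discs $\gamma_n=\Psi_n\circ\gamma$ satisfy the hypotheses of Lemma 8.1 for $V^7$. But Proposition 6.1(a) gives
$$|\gamma_n'(0)|_{\Delta(V^7)}\ge|\gamma_n'(0)|_{\Delta_n}\ge|\gamma'(0)|/C>0.$$
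This is a contradiction. ∎

**Proof of Theorem A in case (R).** By Proposition 8.2, almost every parameter of $E^*\cap\Lambda_2$ is $M$-large for every integer $M$. By Proposition 7.1, $\operatorname{Vol}(E^*\cap\Lambda_2)=0$. Since $E\cap\Lambda_0\subset E^*$, this contradicts the choice of $f_0$. ∎
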